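# The Fomin–Kirillov nonnegativity conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fomin and Kirillov conjectured that every Schubert polynomial, evaluated at the Dunkl elements of their quadratic algebra $\mathcal E_n$, is a nonnegative combination of monomials in the generators $x_{ij}$, $i<j$. We disprove this for every $n\ge 10$, and we show that the proportion of permutations for which it holds tends to zero. The $K$-theoretic and quantum versions also fail, as does the analogous statement in the Nichols algebra. The counterexample is checked by hand.

## 1. Introduction

Let $T_n$ be the free $\mathbb R$-algebra on $x_{ij}$, $1\le i<j\le n$, and put $x_{ji}=-x_{ij}$. The Fomin–Kirillov algebra $\mathcal E_n$ is the quotient of $T_n$ by the relations
$$x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0,$$
where $i,j,k,l$ are distinct. The Dunkl elements $\theta_i=\sum_{j\ne i}x_{ij}$ commute in $\mathcal E_n$ and generate a copy of the cohomology ring of the flag variety $Fl_n$ [FK].

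Call a letter $x_{ij}$ *positive* if $i<j$, and call a word positive if all its letters are. Let $\mathcal E_n^+$ be the cone of nonnegative real combinations of positive words. Let $\mathfrak S_w$ denote the Schubert polynomial of $w$.

**Nonnegativity conjecture** [FK, Conjecture 8.1]. *For every $w\in S_n$, the element $\mathfrak S_w(\theta)=\mathfrak S_w(\theta_1,\dots,\theta_n)$ lies in $\mathcal E_n^+$.*

The original statement also asks for integer coefficients. The conjecture was a principal motivation for $\mathcal E_n$, because an explicit positive expression would give a combinatorial rule for all Schubert structure constants.

**Previous results.** Postnikov [Po] proved the conjecture for elementary and complete symmetric polynomials. Mészáros, Panova and Postnikov [MPP] proved it for Schur polynomials of hooks, of hooks plus a box, and of rectangles of full height or width. Lee [Lee] and Fan, Guo and Xiong [FGX] showed that it implies positivity statements for Chern–Schwartz–MacPherson classes.

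There is a quantum version [FK, Conjecture 14.1]. There is also a $K$-theoretic version due to Lenart and Yong [Le, Conjecture 3.2], restated by Kirillov and Maeno [KM, Conjecture 3.13].

Two other longstanding problems about $\mathcal E_n$ were recently settled. For $n\ge6$ it is infinite-dimensional [A+, Zh], and it differs from its Nichols algebra quotient $\mathcal B_n$ [Zh]. To our knowledge, the nonnegativity conjecture had remained open in all three versions.

**New results.** Put
$$w_*=[1,6,7,2,3,8,9,4,5,10]\in S_{10}.$$
This permutation has length $12$ and two descents.

**Theorem 1.** *For every $n\ge10$ there is a linear functional $\Phi$ on $\mathcal E_n$ that is nonnegative on every positive word and satisfies*
$$\Phi(\mathfrak S_{w_*}(\theta))=-1.$$
*It vanishes outside degree $12$ and factors through $\mathcal B_n$.*

So the conjecture fails even with real coefficients, and even after imposing all the Nichols relations.

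**Theorem 2.** *The proportion of $w\in S_n$ with $\mathfrak S_w(\theta)\in\mathcal E_n^+$ tends to $0$ as $n\to\infty$. The same holds for the image of the cone in $\mathcal B_n$.*

**Corollary 3.** *For $n\ge10$, the quantum and $K$-theoretic nonnegativity conjectures are false. Nonnegativity of Schubert classes also fails in Bazlov's Nichols algebra model in types $B_n$, $C_n$ and $D_n$.*

These results do not exclude other positive rules for Schubert structure constants. We do not settle the case of Grassmannian permutations, and we do not claim that $10$ is minimal.

**The idea.** We construct four nonnegative functionals on $\mathcal E_4$, indexed by two bits, whose value on any one positive word depends on at most one bit. Two copies, placed on disjoint blocks of indices, give sixteen functionals on $\mathcal E_{10}$. On each positive word, and hence on the whole cone, they satisfy a Bell inequality of the kind found by Clauser–Horne [CH] and Hardy [Ha]. On $\mathfrak S_{w_*}(\theta)$ their values are proportional to the Popescu–Rohrlich box [PR], which violates that inequality. No result from physics is used.

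Standard facts about Schubert polynomials are taken from [Mac].

## 2. Positive test functionals

The group $S_n$ acts on $T_n$ and on $\mathbb R[z_1,\dots,z_n]$ by permuting indices. Write $s_{ab}$ for a transposition and $\partial_{ab}=(1-s_{ab})/(z_a-z_b)$.

Following [FK], define an operator $D_{ab}$ on $T_n$, for $a<b$, as follows. It sends $x_{ab}$ to $1$, kills the other positive letters, and satisfies
$$D_{ab}(PQ)=D_{ab}(P)\,Q+s_{ab}(P)\,D_{ab}(Q).$$
With $D_{ba}=-D_{ab}$, we have $gD_{ab}g^{-1}=D_{g(a)g(b)}$ for $g\in S_n$. We write $s_i,\partial_i,D_i$ when $(a,b)=(i,i+1)$.

Each $D_{ab}$ kills the quadratic relations, whose span is $S_n$-stable, so it acts on $\mathcal E_n$. It also acts on $\mathcal B_n$, where it is the usual braided derivation [MS, Ba].

For $J\subseteq[n]$, let $\mathcal D_J$ be the algebra of noncommutative polynomials in the symbols $D_{ab}$ with $a,b\in J$. For $O\in\mathcal D_J$, let $\bar O$ be the operator on polynomials obtained by replacing each $D_{ab}$ with $\partial_{ab}$. Since $g\theta_i=\theta_{g(i)}$ and $D_{ab}\theta_i=\partial_{ab}z_i$, the Leibniz rule gives
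$$O(f(\theta))=(\bar Of)(\theta)\quad\text{in }\mathcal E_n. \tag{1}$$

Let $\varepsilon:T_n\to\mathbb R$ take the constant term. A *test functional* is a functional $\varepsilon O$ with $O\in\mathcal D_{[n]}$. Every test functional factors through $\mathcal E_n$ and $\mathcal B_n$. We call a functional *positive* if it is nonnegative on all positive words.

### 2.1. Gluing

Let $W=y_1\cdots y_m$ be a word, and let $t_p$ be the transposition of the two indices of $y_p$. For $S\subseteq[m]$, let $W_S$ be the subword in the positions $S$. Put
$$W^S=\prod_{q\notin S}g_q(y_q),$$
with the factors in their original order. Here $g_q$ is the product of the $t_p$ with $p\in S$ and $p>q$, written with $p$ decreasing from left to right.

The next formula is a form of the braided coproduct of [FP, MS].

**Lemma 4.** *For every $O\in\mathcal D_{[n]}$,*
$$O(W)=\sum_{S\subseteq[m]}\varepsilon O(W_S)\,W^S.$$

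*Proof.* This is clear for $O=1$. Assume it for $O$, and let $D=D_{ab}$. Then
$$D(W)=\sum_pD(y_p)\,W^{\{p\}}.$$
Index the letters of $W^{\{p\}}$ by their original positions. Their transpositions are $t_pt_qt_p$ for $q<p$ and $t_q$ for $q>p$. Hence $(W^{\{p\}})^S=W^{S\cup\{p\}}$ whenever $p\notin S$.

Apply the formula for $O$ and collect terms according to $S'=S\cup\{p\}$. The coefficient attached to $W^{S'}$ in $OD(W)$ is
$$\sum_{p\in S'}D(y_p)\,\varepsilon O\big((W^{\{p\}})_{S'\setminus\{p\}}\big)=\varepsilon OD(W_{S'}).$$
Induction and linearity finish the proof. ∎

Given disjoint sets $J_1,\dots,J_r\subseteq[n]$, call a letter *internal* if both its indices lie in the same $J_k$. For $a,b\in J_k$, the operator $D_{ab}$ deletes only internal letters and sends noninternal letters to noninternal letters. It leaves unchanged the letters internal to the other sets. Therefore, for $O_k\in\mathcal D_{J_k}$,
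$$\varepsilon O_1\cdots O_r(W)=
\begin{cases}\prod_k\varepsilon O_k(W|_{J_k})&\text{if all letters of $W$ are internal},\\ 0&\text{otherwise.}\end{cases} \tag{2}$$
Here $W|_{J}$ is the subword of letters with both indices in $J$.

**Lemma 5 (gluing).** *Let $J_1,\dots,J_r$ be disjoint intervals, and let $O$ be a linear combination of products $O_1\cdots O_r$ with $O_k\in\mathcal D_{J_k}$. Suppose $\varepsilon O$ is positive. Let $\psi$ be a positive functional that vanishes on every word containing an internal letter. Then $\psi O$ is positive.*

*Proof.* For a positive word $W$, Lemma 4 gives
$$\psi O(W)=\sum_S\varepsilon O(W_S)\,\psi(W^S).$$
The first factor of each term is nonnegative. If it is nonzero, all letters of $W_S$ are internal by (2). Each $g_q$ then preserves every $J_k$ and fixes the remaining indices.

Because the $J_k$ are intervals, $g_q$ sends positive noninternal letters to positive letters. It sends internal letters to internal letters. So $W^S$ either is positive or contains an internal letter. In both cases $\psi(W^S)\ge0$. ∎

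### 2.2. Paths in the Bruhat graph

We use Lee's extended Bruhat operators [Lee]. Let $T_n$ act on the right on $\mathbb R S_n$ by
$$u\cdot x_{ab}=\begin{cases}us_{ab}&\text{if }u(a)<u(b),\\0&\text{otherwise,}\end{cases}\qquad(a<b).$$
Thus $x_{ab}$ swaps the entries in positions $a$ and $b$, provided that the smaller entry is on the left. Let $\varphi_{u,v}(W)$ be the coefficient of $v$ in $u\cdot W$. On a positive word it equals $0$ or $1$.

**Lemma 6.** *Each $\varphi_{u,v}$ is a positive test functional. Moreover, $\varepsilon D_{i_1}\cdots D_{i_d}$ is positive whenever $s_{i_1}\cdots s_{i_d}$ is reduced.*

*Proof.* We claim that
$$(us_i)\cdot W=(u\cdot s_i(W))\,s_i+u\cdot D_i(W).$$
For a positive letter other than $x_{i,i+1}$, this is immediate, because its image under $s_i$ is positive. For $W=x_{i,i+1}$, it says that exactly one of $u(i)<u(i+1)$ and $u(i)>u(i+1)$ holds. The Leibniz rule extends the identity to all words. Taking coefficients gives
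$$\varphi_{us_i,v}=\varphi_{u,vs_i}\circ s_i+\varphi_{u,v}\circ D_i. \tag{3}$$

For the longest permutation $w_0$, we have $\varphi_{w_0,v}=\delta_{w_0,v}\,\varepsilon$. Test functionals are closed under composition with $D_i$. They are closed under composition with $s_i$ because $\varepsilon Os_i=\varepsilon(s_iOs_i)$. So (3) proves the first assertion by downward induction on $\ell(u)$.

Now take $v=w_0$, $us_i<u$, and $d=\ell(w_0)-\ell(us_i)$. Every allowed swap increases length, so $\varphi_{u,w_0s_i}$ vanishes in degree $d$. By (3) and induction, $\varepsilon D_{i_1}\cdots D_{i_d}$ is the degree $d$ part of $\varphi_{w_0s_{i_1}\cdots s_{i_d},\,w_0}$. It is therefore positive. ∎

## 3. Four operators on four indices

**Proposition 7.** *There are homogeneous elements $O_{ij}\in\mathcal D_{[4]}$ of degree $3$, indexed by $i\in\{1,2\}$ and $j\in\{3,4\}$, with the following properties.*

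1. *For each positive word $U$, the number $\varepsilon O_{ij}(U)$ is $0$ or $1$. As a function of $(i,j)$, it is independent of $i$ or independent of $j$.*
2. *If $f$ is symmetric in $z_1,z_2$ and in $z_3,z_4$, then*
$$\bar O_{ij}f=(\partial_1\partial_3\partial_2f)(z_i,z_j,z_{i'},z_{j'}),$$
*where $\{i,i'\}=\{1,2\}$ and $\{j,j'\}=\{3,4\}$.*

*Proof.* Take two low labels $L,L'$ and two high labels $H,H'$. For each $(i,j)$, order them totally so that both low labels precede both high labels, and
$$L\prec L'\iff i=1,\qquad H\prec H'\iff j=4.$$
This order identifies arrangements of the labels with permutations. By Lemma 6, there is a homogeneous $O_{ij}$ of degree $3$ such that $\varepsilon O_{ij}$ is the indicator of the positive words of length $3$ that carry
$$(L',L,H,H')\quad\text{to}\quad(H,H',L,L')$$
by allowed swaps.

*Proof of (1).* The word $U$ determines which pairs of labels are swapped, regardless of their order. To reach the final arrangement, at least two of the three swaps must exchange a low label with a high one. Hence $U$ cannot compare both $L$ with $L'$ and $H$ with $H'$. This proves (1).

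*Proof of (2).* Both sides are linear over the ring $\Lambda$ of symmetric polynomials in $z_1,\dots,z_4$. Both lower degree by $3$.

Put $\delta=z_1+z_2$ and $e=z_1+z_2+z_3+z_4$. The quotient of $\mathbb R[z_1,\dots,z_4]^{S_2\times S_2}$ by the ideal generated by $\Lambda_{>0}$ is $H^*(\mathrm{Gr}(2,4))$. Its top two graded pieces are spanned by $\delta^3$ and $\delta^4$. So the invariant ring is generated as a $\Lambda$-module by $\delta^3$, $\delta^4$, and elements of degree at most $2$. It suffices to check $f=\delta^3$ and $f=\delta^4$.

Call $x_{ab}$ *crossing* if $a\le2<b$. We work in $\mathcal E_5$, where $\theta_1,\dots,\theta_4$ are linearly independent and $\theta_1+\theta_2$ is the sum of the crossing letters. By (1) of Section 2 and Lemma 4,
$$\bar O_{ij}\delta^3=\sum_U1,\qquad
\bar O_{ij}\delta^4=\sum_U\lambda(U),\qquad
\lambda(U)=\delta+t_3\delta+t_3t_2\delta+t_3t_2t_1\delta.$$
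The sums run over words $U$ of three crossing letters with $\varepsilon O_{ij}(U)=1$. The transpositions of $U$ are $t_1,t_2,t_3$, in that order.

Such a word uses only indices in $[4]$. Each of the four possible first letters puts one label in its final position and leaves a $3$-cycle. That cycle has exactly one factorization into two crossing transpositions. This gives the complete list:

| $U$ | allowed when | $\lambda(U)$ |
|---|---|---|
| $x_{13}x_{23}x_{24}$ | $i=1$ | $2e+z_1-z_2$ |
| $x_{24}x_{14}x_{13}$ | $i=2$ | $2e+z_2-z_1$ |
| $x_{14}x_{13}x_{23}$ | $j=3$ | $2e+z_3-z_4$ |
| $x_{23}x_{24}x_{14}$ | $j=4$ | $2e+z_4-z_3$ |

Consequently
$$\bar O_{ij}\delta^3=2,\qquad \bar O_{ij}\delta^4=3e+2(z_i+z_j).$$

For the other side, write $h_d$ for the complete symmetric polynomial. Then
$$\partial_3\partial_2\delta^m=h_{m-2}(z_1+z_2,\,z_1+z_3,\,z_1+z_4).$$
This equals $2z_1+e$ for $m=3$, and $2z_1^2+3ez_1+h_2(z_1,\dots,z_4)$ for $m=4$. Applying $\partial_1$ gives $2$ and $3e+2(z_1+z_2)$. The substitution in (2) turns these into the required values. ∎

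## 4. The separating functional

Shift the operators of Proposition 7 to the intervals
$$I=\{2,3,4,5\},\qquad I'=\{6,7,8,9\}.$$
Denote the copies on $I$ by $A_{ij}$, with $i\in\{2,3\}$ and $j\in\{4,5\}$. Denote the copies on $I'$ by $B_{kl}$, with $k\in\{6,7\}$ and $l\in\{8,9\}$. Define
$$\begin{aligned}
\Omega&=A_{25}B_{68}+A_{24}B_{69}+A_{35}B_{79}-A_{25}B_{69},\\
\Gamma&=D_{12}\,D_{6,10}\,D_{26}\,D_{38}\,D_{47}\,D_{59},\\
\Xi&=\Gamma\Omega,\qquad \Phi=\varepsilon\Xi.
\end{aligned}$$

**Proposition 8.** *The test functional $\Phi$ is positive.*

*Proof.* We first show that $\varepsilon\Omega$ is positive. By (2), it suffices to treat a positive word $W$ whose letters are all internal to $I$ or $I'$. Put
$$a_{ij}=\varepsilon A_{ij}(W|_I),\qquad b_{kl}=\varepsilon B_{kl}(W|_{I'}).$$
These numbers lie in $\{0,1\}$, and we must prove
$$a_{25}b_{69}\le a_{25}b_{68}+a_{24}b_{69}+a_{35}b_{79}. \tag{4}$$
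We may assume $a_{25}=b_{69}=1$. There are three cases.

- If $b_{kl}$ is independent of $l$, then $a_{25}b_{68}=1$.
- If $a_{ij}$ is independent of $j$, then $a_{24}b_{69}=1$.
- Otherwise, Proposition 7(1) shows that $a_{ij}$ is independent of $i$ and $b_{kl}$ is independent of $k$. Then $a_{35}b_{79}=1$.

This proves (4).

Next, $\Gamma$ is a product of operators on the disjoint sets
$$\{1,2,6,10\},\quad\{3,8\},\quad\{4,7\},\quad\{5,9\}. \tag{5}$$
After order-preserving relabelling, these operators are $D_1D_3D_2$ and three copies of $D_1$. So $\varepsilon\Gamma$ is positive by Lemma 6 and (2).

Each set in (5) meets each of $I$ and $I'$ in one point. By (2), $\varepsilon\Gamma$ therefore vanishes on every word containing a letter internal to $I$ or $I'$. Now apply Lemma 5. ∎

## 5. Evaluation and proof of Theorem 1

Put $\int g=(\bar\Gamma g)(0)$. By (1), we need the numbers $\int\bar A_{ij}\bar B_{kl}\mathfrak S_{w_*}$.

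### 5.1. Reduction to a determinant

Recall that $\partial_r\mathfrak S_w=\mathfrak S_{ws_r}$ if $w(r)>w(r+1)$, and $\partial_r\mathfrak S_w=0$ otherwise. The descents of $w_*$ are $3$ and $7$. So $\mathfrak S_{w_*}$ has the symmetries required by Proposition 7(2) on both intervals, with the other variables treated as constants. Also,
$$(\partial_2\partial_4\partial_3)(\partial_6\partial_8\partial_7)\,\mathfrak S_{w_*}=\mathfrak S_v,
\qquad v=[1,2,6,3,7,4,8,5,9,10].$$

The polynomial $\mathfrak S_v$ is the flagged Schur polynomial of shape $(3,2,1)$ with flags $(3,5,7)$; compare [Wa]. To see this directly, start from
$$\mathfrak S_{[6,7,8,1,2,3,4,5,9,10]}=(z_1z_2z_3)^5=\det\big(h_{5-r+c}(z_1,\dots,z_r)\big)_{r,c=1}^3.$$
Apply $\partial_3,\partial_4,\partial_5,\partial_6$, then $\partial_2,\partial_3,\partial_4$, then $\partial_1,\partial_2$. This produces $\mathfrak S_v$. Each step acts on a single row, by the rule $\partial_rh_d(z_1,\dots,z_r)=h_{d-1}(z_1,\dots,z_{r+1})$.

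Proposition 7(2) now gives
$$\bar A_{ij}\bar B_{kl}\mathfrak S_{w_*}=
\det\begin{pmatrix}
h_3(X)&h_4(X)&h_5(X)\\
h_1(Y)&h_2(Y)&h_3(Y)\\
0&1&h_1(Z)
\end{pmatrix}, \tag{6}$$
where
$$X=(z_1,z_i,z_j),\qquad Y=(z_1,\dots,z_5),\qquad Z=(z_1,\dots,z_5,z_k,z_l).$$

### 5.2. A small quotient ring

The functional $\int$ kills the ideal generated by

- the homogeneous symmetric polynomials of positive degree in the variables of any one set in (5);
- the squares $z_1^2$ and $z_{10}^2$.

Indeed, multiplication by a polynomial of the first kind commutes with $\bar\Gamma$. The variables $z_1$ and $z_{10}$ each occur in only one factor of $\bar\Gamma$, and either of those factors can be applied last.

We work modulo this ideal. Put $\eta=z_1+z_2$ and $\zeta=-z_{10}$. Then
$$z_6=\zeta-\eta,\quad z_7=-z_4,\quad z_8=-z_3,\quad z_9=-z_5,$$
$$z_1^2=\zeta^2=z_3^2=z_4^2=z_5^2=0.$$
Moreover,
$$\sum_{d\ge0}h_d(z_1,z_2)=(1-z_6)(1-z_{10})=1+\eta+\zeta\eta. \tag{7}$$
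Comparing terms of degree $2$ gives $\eta^2=(z_1+\zeta)\eta$. Directly from the definition of $\bar\Gamma$,
$$\int z_1\zeta\eta\,z_3z_4z_5=1. \tag{8}$$

### 5.3. The sixteen values

By (7), the series $\sum_dh_d(X)$ equals $(1+\eta+\zeta\eta)(1+z_j)$ if $i=2$. It equals $(1+z_1)(1+z_3)(1+z_j)$ if $i=3$. In both cases $h_4(X)=h_5(X)=0$.

The determinant (6) is therefore $P_{ij}Q_{kl}$, where
$$P_{2j}=\zeta\eta z_j,\qquad P_{3j}=z_1z_3z_j,\qquad Q_{kl}=h_1(Z)h_2(Y)-h_3(Y).$$

Let $e_1,e_2,e_3$ be the elementary symmetric polynomials in $z_3,z_4,z_5$. By (7),
$$h_2(Y)=\zeta\eta+\eta e_1+e_2,\qquad h_3(Y)=\zeta\eta e_1+\eta e_2+e_3.$$
For $kl=68,\ 69,\ 78,\ 79$, the values of $h_1(Z)$ are respectively
$$\zeta+z_4+z_5,\qquad \zeta+z_3+z_4,\qquad \eta+z_5,\qquad \eta+z_3.$$
Multiplying out gives
$$\begin{aligned}
Q_{68}&=\zeta e_2+\zeta\eta(z_4+z_5)+\eta z_4z_5+e_3,\\
Q_{69}&=\zeta e_2+\zeta\eta(z_3+z_4)+\eta z_3z_4+e_3,\\
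Q_{78}&=z_1\eta(\zeta+e_1)+\eta z_5(\zeta+z_3+z_4),\\
Q_{79}&=z_1\eta(\zeta+e_1)+\eta z_3(\zeta+z_4+z_5).
\end{aligned}$$
Using $\zeta\eta^2=z_1\zeta\eta$ and (8), we obtain the values of $\int P_{ij}Q_{kl}$:

| | $kl=68$ | $69$ | $78$ | $79$ |
|---|---|---|---|---|
| $ij=24$ | 0 | **0** | 1 | 1 |
| $25$ | **0** | **1** | 0 | 1 |
| $34$ | 1 | 0 | 1 | 0 |
| $35$ | 1 | 1 | 0 | **0** |

Only the bold entries are needed. The three zeros follow from
$$Q_{68}\in(\zeta,z_5),\qquad Q_{69}\in(\zeta,z_4),\qquad Q_{79}\in(z_1,z_3).$$
The remaining entry follows from $P_{25}Q_{69}=\zeta\eta^2z_3z_4z_5$. Hence
$$\Phi(\mathfrak S_{w_*}(\theta))=0+0+0-1=-1.$$

By Proposition 8, $\Phi$ is positive. It is a test functional of degree $12$, so it factors through $\mathcal E_n$ and $\mathcal B_n$. This proves Theorem 1. ∎

## 6. Failure for almost all permutations

**Proposition 9.** *Let $w\in S_n$, and suppose that $w(j+1),\dots,w(j+10)$ are in the same relative order as $w_*$. Let $M$ be the largest and $m$ the tenth smallest of $w(1),\dots,w(j+10)$. If $M+10m\le n$, then some positive test functional is negative on $\mathfrak S_w(\theta)$.*

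*Proof.* Shift $\Xi$ to the interval $J=\{j+1,\dots,j+10\}$. Let $u$ be obtained from $w$ by sorting the entries in positions $J$ increasingly.

**Step 1: $\bar\Xi\,\mathfrak S_w=-\mathfrak S_u$.**

Every $\partial_{ab}$ is conjugate to a simple divided difference, and $s_r=1-(z_r-z_{r+1})\partial_r$. By the Leibniz rule we can therefore write
$$\bar\Xi=\sum_{\pi\in S_J}p_\pi\partial_\pi. \tag{9}$$
Here $\partial_\pi$ is the product along a reduced word of $\pi$. The coefficient $p_\pi$ is a homogeneous polynomial of degree $\ell(\pi)-12$, and it is zero if this number is negative.

Among the $\pi$ of length at least $12$, only the shifted copy of $w_*$ has $\partial_\pi\mathfrak S_w\ne0$. For that $\pi$ the result is $\mathfrak S_u$. The same argument applied to $\mathfrak S_{w_*}$, together with Theorem 1, shows that its coefficient is $-1$.

**Step 2: a positive test functional $\psi$ that avoids $J$ and has $\psi(\mathfrak S_u(\theta))>0$.**

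Here "avoids $J$" means that $\psi$ vanishes on every word containing a letter internal to $J$. We use three standard facts about $H^*(Fl_n)$:

- Monk's rule;
- nonnegativity of the structure constants $c_{\pi,\sigma}^{\tau}$;
- $c_{\pi,\sigma}^{\tau}=1$ when the Lehmer code of $\tau$ is the sum of the codes of $\pi$ and $\sigma$.

The last fact follows by comparing leading monomials.

Note that $M-j\ge m\ge10$. Define $u'\in S_n$ by
$$u'(i)=M+1-i\quad(i\le j),\qquad u'(j+r)=m+1-r\quad(1\le r\le10),$$
with the remaining values in decreasing order. The first $j+10$ entries of $u$ are at most $M$. At least $r$ of its first $j+r$ entries are at most $m$. The tableau criterion for Bruhat order therefore gives $u\le u'$.

Let $\alpha$ have Lehmer code
$$(\underbrace{10m,\dots,10m}_{j},\,9m,\,8m,\dots,m,\,0,\dots,0).$$
Let $\beta'$ have code equal to the sum of the codes of $u'$ and $\alpha$. The inequality $M+10m\le n$ ensures that $\alpha,\beta'\in S_n$. For $i\le j$ and $1\le r\le10$,
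$$\begin{aligned}
\alpha(i)&=10m+i,&\qquad \alpha(j+r)&=(10-r)m+1,\\
\beta'(i)&=10m+M+1-i,&\qquad \beta'(j+r)&=(11-r)m+1-r.
\end{aligned} \tag{10}$$

Put $\rho=\sum_i\mathfrak S_{s_i}$ and $N=\ell(u')-\ell(u)$. By Monk's rule, $\mathfrak S_{u'}$ occurs in $\rho^N\mathfrak S_u$. Since $c_{u',\alpha}^{\beta'}=1$, nonnegativity shows that $\mathfrak S_{\beta'}$ occurs in $\rho^N\mathfrak S_u\mathfrak S_\alpha$. Hence $c_{u,\alpha}^{\beta}>0$ for some $\beta\le\beta'$.

Let $\psi$ be the degree $\ell(u)$ part of $\varphi_{\alpha,\beta}$. It is a positive test functional. Since $\ell(\beta)-\ell(\alpha)=\ell(u)$, it detects exactly the saturated Bruhat chains from $\alpha$ to $\beta$. Monk's rule gives
$$\psi(\mathfrak S_u(\theta))=c_{u,\alpha}^{\beta}>0.$$

The numbers $\#\{i\le k:\pi(i)>t\}$ are monotone in $\pi$ for Bruhat order. By (10), they agree for $\pi=\alpha$ and $\pi=\beta'$ whenever $j\le k\le j+10$ and $t\in\{0,m,\dots,10m\}$. Thus every $\pi\in[\alpha,\beta']$ satisfies
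$$(10-r)m<\pi(j+r)\le(11-r)m\qquad(1\le r\le10).$$
No chain in this interval can swap two positions of $J$. So $\psi$ avoids $J$.

**Step 3.** By Lemma 5 and Proposition 8, the test functional $\psi\Xi$ is positive. By Steps 1 and 2, its value on $\mathfrak S_w(\theta)$ is $-c_{u,\alpha}^{\beta}<0$. ∎

**Proof of Theorem 2.** Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. Let $M_j$ and $m_j$ be the largest and the tenth smallest of $U_1,\dots,U_{j+10}$. Let $E_j$ be the event that $U_{j+1},\dots,U_{j+10}$ have the relative order of $w_*$ and that $M_j+10m_j<1$.

Order statistics are independent of relative order. Their spacings are distributed as independent standard exponential variables $\xi_0,\dots,\xi_{j+10}$ divided by their sum. Hence
$$\Pr(E_j)=\frac1{10!}\Pr\big(\xi_{j+10}>10(\xi_0+\dots+\xi_9)\big)=\frac{1}{10!\,11^{10}}.$$
This does not depend on $j$, so with positive probability infinitely many $E_j$ occur.

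A permutation of finitely many $U_i$ affects only finitely many $E_j$. By the Hewitt–Savage zero–one law, infinitely many $E_j$ occur almost surely. In particular, $\Pr(E_0\cup\dots\cup E_K)\to1$ as $K\to\infty$.

Fix $K$ and choose $w\in S_n$ uniformly. As $n\to\infty$, the vector $(w(1)/n,\dots,w(K+10)/n)$ converges in distribution to $(U_1,\dots,U_{K+10})$. The union $E_0\cup\dots\cup E_K$ is defined by an open condition. So the lower limit of the probability that Proposition 9 applies to $w$ is at least $\Pr(E_0\cup\dots\cup E_K)$. Now let $K\to\infty$. ∎

## 7. Proof of Corollary 3

**Quantum cohomology.** The algebra $\mathcal E_n^q$ is obtained by replacing $x_{i,i+1}^2=0$ with $x_{i,i+1}^2=q_i$. The quantum conjecture asserts that each quantum Schubert polynomial, evaluated at the Dunkl elements, is a nonnegative combination of positive words. Setting $q=0$ and $w=w_*$ contradicts Theorem 1.

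**$K$-theory.** The multiplicative Dunkl elements of [KM] are
$$\Theta_j=(1-x_{j-1,j})\cdots(1-x_{1j})\,(1+x_{jn})\cdots(1+x_{j,j+1}).$$
Conjecture 3.13 of [KM] asserts that the Grothendieck polynomial $\mathcal G_w$, evaluated at the elements $\Theta_j-1$, is a nonnegative combination of positive words.

The lowest term of $\Theta_j-1$ is $\theta_j$, and the lowest term of $\mathcal G_w$ is $\mathfrak S_w$. Since $\Phi$ vanishes outside degree $12$,
$$\Phi\big(\mathcal G_{w_*}(\Theta_1-1,\dots,\Theta_n-1)\big)=-1.$$
The formulation with alternating signs in [Le] has the same lowest term, so it fails too.

**Other classical types.** Let $W$ be a Weyl group of type $B_n$, $C_n$ or $D_n$ with $n\ge10$. Regard $S_{10}$ as the standard parabolic subgroup permuting $z_1,\dots,z_{10}$. Bazlov's model [Ba] is the algebra map $\mu$ into the Nichols algebra $\mathcal B_W$ given on linear forms by
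$$\mu(\lambda)=\sum_{\gamma>0}\langle\lambda,\gamma^\vee\rangle[\gamma].$$
It intertwines divided differences with the braided derivations. In particular, $\varepsilon\Xi$ defines a functional on $\mathcal B_W$.

Reflections in $S_{10}$ preserve the set of roots outside the subsystem $A_9$. So $\varepsilon\Xi$ kills every word containing such a root. On the remaining words it agrees with $\Phi$. It is therefore nonnegative on all words in positive roots.

Let $\sigma$ be the Schubert class of $w_*\in W$. For $\pi\in S_{10}$ of length at least $12$, we have $\partial_\pi\sigma=\delta_{\pi,w_*}$. By (9), $\varepsilon\Xi(\mu(\sigma))=-1$. ∎
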